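\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\GK}{GK}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HB}{H}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}

\begin{document}

\title{Artin's conjecture for noncommutative surfaces with a normal element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Artin's conjecture on the birational classification of
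noncommutative surfaces for every noetherian graded domain of GK-dimension
$3$ which is generated in degree $1$ and has a homogeneous normal element of
positive degree. The base field is uncountable, algebraically closed and of
characteristic zero. The surface may have arbitrary singularities, and the
divisor of the normal element may be reducible, nonreduced and noncommutative.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Which division rings occur as function fields of noncommutative projective
surfaces? Artin conjectured an answer in \cite{Ar}. In this paper we show that
his answer is correct, in characteristic zero, for surfaces which carry an
ample divisor. We state the results first, and then discuss earlier work and
the method of proof.

Fix an uncountable algebraically closed field $k$ of characteristic zero. As in
\cite{Ro}, a \emph{cfg} algebra is a connected $\mb N$-graded, finitely
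generated algebra. A noetherian cfg domain $A$ has a graded quotient ring
$D(A)[z^{\pm1};\theta]$, and $D(A)$ is its \emph{skew field of functions}. A
division algebra is \emph{on Artin's list} if it is one of the following:
\begin{enumerate}
\item a division algebra which is finite over its center;
\item $K(t;\sigma)$ or $K(t;\delta)$, where $K$ is the function field of a
curve, $\sigma$ an automorphism and $\delta$ a derivation;
\item $D(S)$, where $S$ is a three-dimensional generic Sklyanin algebra.
\end{enumerate}
The conjecture predicts that $D(A)$ is on this list whenever $\GK A=3$. Our main
result is the following.

\begin{theorem}\label{graded-thm}
Let $A$ be a noetherian cfg domain of GK-dimension $3$ which is generated in
degree $1$. If $A$ has a nonzero homogeneous normal element of positive degree,
then $D(A)$ is on Artin's list.
\end{theorem}

We prove it in the following affine form.

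\begin{theorem}\label{main-thm}
Let $R$ be a domain of GK-dimension $2$, generated by a finite-dimensional
subspace $V\ni1$. If $\bigoplus_n V^n/V^{n-1}$ is noetherian, then the quotient
division ring of $R$ is on Artin's list.
\end{theorem}

\noindent
To deduce Theorem~\ref{graded-thm}, let $g\in A_j$ be normal, and put
$R=A[g^{-1}]_0$ and $V=A_jg^{-1}$. The Rees ring of $R$ is a twist of $A^{(j)}$,
so it is noetherian, and the quotient ring of $R$ is $D(A)$.

Nothing further is assumed about $A/gA$. It need not be a domain, or semiprime,
or a twisted homogeneous coordinate ring. Nor do we assume that $A$ is a maximal
order, is Gorenstein, or has any smoothness property. For example,
Theorem~\ref{main-thm} applies to every domain of GK-dimension $2$ having a
filtration whose associated graded ring is a commutative cfg algebra, since a
suitable Veronese of the Rees ring is then generated in degree $1$.

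Most earlier work starts from a surface on the list. The blowups of the Sklyanin
algebra were constructed and characterized ring-theoretically in \cite{Ro}, and
this program was continued in \cite{RSS1,RSS2}. Birational maps among planes,
ruled surfaces and their blowups are studied in \cite{PV,Ra1}. Closer to our
problem, Chan and Nyman \cite{CN} show that a smooth surface with a suitable
extremal rational curve is ruled. Rains \cite{Ra2} constructs a conjecturally
exhaustive family of filtered deformations of elliptic algebras. As far as we
know, no published result deduces the conjecture from the existence of a normal
element.

Artin arrived at his list by considering deformations of orders on commutative
surfaces. We turn this heuristic into a proof by reducing modulo large primes, a
device familiar from \cite{BK}. Section~\ref{order-sec} collects facts about
orders, with the canonical divisor of \cite{CI} in the leading role. The basic
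tool there is an inequality for reduced norms, proved as in Tsen's theorem. In
Section~\ref{red-sec} we show that the reductions of $R$ are PI; for commutative
associated graded rings this is due to Bell \cite{Be}, whose use of $p$th powers
we borrow. In Section~\ref{center-sec} we find that the centers are ruled
surfaces and that the ramification divisor is anticanonical. This does not yet
say anything in characteristic zero, because the elements which exhibit the
ruling might have degrees growing with $p$. The bound in
Section~\ref{euler-sec} rules this out, and Section~\ref{main-sec} lifts the
ruling.

We do not prove the conjecture in full. What remains, in characteristic zero, is
contained in the following questions.

\begin{question}
If $A$ is as in Artin's conjecture and $D(A)$ is not PI, is $A$ birational to an
algebra with a normal element?
\end{question}

\begin{question}
Can generation in degree $1$ be dropped from Theorem~\ref{graded-thm}? The
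difficulty is that the idealizer rings which then arise do not stay noetherian
modulo $p$.
\end{question}

\section{Orders on surfaces}\label{order-sec}

In this section $\F$ is an algebraically closed field of characteristic $p>0$,
$X$ is a smooth projective surface over $\F$, and $\mc D$ is a central simple
$\F(X)$-algebra of degree $r$ with Brauer class $\alpha$.

Let $E\subset X$ be an irreducible curve. The completion of $\mc D$ at $E$ is
$M_{N_E}(\mathsf D_E)$, where $\mathsf D_E$ is a division algebra of degree
$e_E=r/N_E$. By Tsen's theorem the residue ring of $\mathsf D_E$ is a field
$\kappa_E$, the function field of a smooth projective curve $\wt E$. Since
$\kappa_E/\F(E)$ is a simple extension, the ramification index and the residue
degree of $\mathsf D_E$ both equal $e_E$. Conjugation by a uniformizer $\pi_E$
gives an automorphism $\sigma_E$ of $\kappa_E$, whose order is the separable
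degree of $\kappa_E/\F(E)$. Write the different of $\mathsf D_E$ as
$(\pi_E^{e_E\delta_E})$, and put
\[
\Delta=\sum_E\delta_EE,\qquad K_\alpha=K_X+\Delta .
\]
Every maximal order $\Lambda$ in $\mc D$ on $X$ is locally free, with
$c_1(\Lambda)\equiv-r^2\Delta/2$.

\begin{lemma}\label{cond-lem}
There is an integer $a_E\geq0$ such that
\[
(1-p^{-1})a_E-e_E^{-1}\leq\delta_E\leq(1-e_E^{-1})a_E .
\]
We have $a_E=0$ if and only if $e_E=1$, and $a_E\leq1$ if and only if
$\kappa_E/\F(E)$ is separable; in that case $\delta_E=1-e_E^{-1}$. If $a_E>1$,
then $p\mid e_E$, $\delta_E>1$ for $p>2$, and $a_E$ is unchanged when $\alpha$ is
multiplied by an integer prime to $p$.
\end{lemma}

\begin{proof}
Normalize the valuation so that a local equation of $E$ has value $1$. Then
$\lambda=\delta_E+e_E^{-1}$ is the largest number such that all elements of value
$>-\lambda$ have integral reduced trace. Let $\mathsf D_1$ be the centralizer of a
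maximal unramified subfield of $\mathsf D_E$. Its degree $q$ is a power of $p$.
For a suitable uniformizer, $\mathsf D_E=\bigoplus_i\mathsf D_1\pi_E^i$. The
nonzero elements of different summands have different values, and the trace
vanishes on the summands with $i\neq0$. So $\lambda$ is the same for
$\mathsf D_1$ as for $\mathsf D_E$. If $q=1$, then $\lambda=1$.

Suppose $q>1$, and let $\beta$ be the class of $\mathsf D_1$. Its residue
extension is purely inseparable. Yamazaki's conductor formula \cite{Ya1,Ya2} says
that the exponent of the different of such an algebra is
\[
q\lambda-1=\sum_{j=1}^{q-1}\big(1+\sw(j\beta)\big).
\]
Here $\sw$ is Kato's Swan conductor \cite{Ka}. It is an integer, invariant under
unramified base change; $w=\sw(\beta)$ is positive; and $\sw(j\beta)\leq w$, with
equality if $p\nmid j$. Thus $w(1-p^{-1})\leq\lambda-1\leq w(1-q^{-1})$, and we
take $a_E=1+w$.
\end{proof}

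\begin{lemma}\label{norm-lem}
\begin{enumerate}
\item Let $U\subseteq\mc D$ be a finite-dimensional $\F$-subspace whose nonzero
elements are invertible. If $\Nrd(U)\subseteq\HB^0(X,Z)$ for a divisor $Z$, then
$\dim U\leq h^0(X,Z)$.
\item If $\alpha$ has index $r_0>1$, then $K_X+\frac{r_0}{r_0-1}\Delta$ is
pseudoeffective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The norm is given by $h^0(X,Z)$ forms on $U$ having no common nontrivial
zero.

(2) We may assume that $\mc D$ is a division ring. For $Z$ ample and $\Lambda$
maximal, (1) gives $h^0(\Lambda\otimes\mc O(nZ))\leq h^0(X,r_0nZ)$. By
Riemann-Roch the two sides have the same quadratic term. Their linear terms give
$-r_0^2K_\alpha\cdot Z\leq-r_0K_X\cdot Z$, as required.
\end{proof}

Fix a maximal order $\Lambda$. For a divisor $Z=\sum z_EE$, let $\mc L(Z)$ be the
reflexive lattice in $\mc D$ whose stalk at each $E$ is
$(\operatorname{rad}\Lambda_E)^{-z_E}$. Thus
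$\mc L(Z)\mc L(Z')\subseteq\mc L(Z+Z')$, and the norm of a section of $\mc L(Z)$
is a section of $\mc O(\sum N_Ez_EE)$. Put $\mc G_E(Z)=\mc L(Z)/\mc L(Z-E)$.

\begin{lemma}\label{adj-lem}
If $E$ is smooth, then $e_EK_\alpha\cdot E\geq K_X\cdot E$. Suppose that equality
holds. Then $\wt E$ has the same genus as $E$, and there is a bundle $\mc V_E$ of
rank $N_E$ on $\wt E$ such that, for every $Z$,
\[
\mc G_E(Z)\cong\mc Hom(\mc V_E,\mc V_E'\otimes\mc N_Z).
\]
Here $\mc V_E'$ is the pullback of $\mc V_E$ by a power of $\sigma_E$, and
$\mc N_Z$ is invertible. If $e_{E'}=e_E$ for all components $E'$ of $Z$, then
$\deg\mc N_Z=Z\cdot E$.
\end{lemma}

\begin{proof}
We omit the subscript $E$. The sheaf $\mc G(0)$ is an order in $M_N(\kappa)$. So
multiplication followed by the reduced trace is a generically perfect pairing
$\mc G(Z)\times\mc G(-Z)\to\mc O_{\wt E}$. Enlarging both sheaves to
$\mc O_{\wt E}$-modules and using Riemann-Roch, we get
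\[
\chi(\mc G(Z))+\chi(\mc G(-Z))\leq2N^2(1-g(\wt E))\leq2N^2(1-g(E)).
\]
Add these inequalities for the divisors $Z-iE$ with $0\leq i<e$. The left side
becomes
\[
\chi\big(\mc L(Z)|_E\big)+\chi\big(\mc L(-Z+(e-1)E)|_E\big)
=-r^2(K_\alpha\cdot E+E^2/e),
\]
and the right side becomes $-r^2(K_X\cdot E+E^2)/e$. This proves the inequality.

In the case of equality, the genera agree, every $\mc G(Z)$ is a bundle on
$\wt E$, and all the pairings are perfect. Then $\mc G(0)$ is Azumaya, so it is
$\mc End(\mc V)$ by Tsen's theorem. Moreover $\mc G(Z)$ is an invertible bimodule
over it with inverse $\mc G(-Z)$. Hence $\mc G(Z)\mc G(Z')=\mc G(Z+Z')$, and
$\deg\mc N_Z$ is additive in $Z$. The last assertion follows from
$\mc G(eZ)=\mc G(0)\otimes\mc O(Z)$.
\end{proof}

\section{Reduction modulo $p$}\label{red-sec}

For the rest of the paper $R$ and $V$ are as in Theorem~\ref{main-thm}, and $R$ is
not PI. Put $\wt R=\bigoplus V^nt^n$, $G=\wt R/t\wt R$ and $f(n)=\dim V^n$. We are
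free to replace $V$ by a power.

\begin{proposition}\label{model-prop}
After replacing $V$ by a power, $\wt R$ has a flat graded form over a finitely
generated subring $\Theta\subset k$. Its geometric fibers $\wt R_s$ at closed
points $s\in\Spec\Theta$ are Rees rings of algebras $R_s$ with the following
properties.
\begin{enumerate}
\item $\wt R_s$ is strongly noetherian, and every finitely generated graded
module has a Hilbert polynomial. In particular $f(n)=cn^2/2+c'n+c''$ for $n\gg0$,
where $c$ is a positive integer.
\item The ideals of $G_s$ of GK-dimension $\leq1$ have multiplicity bounded
independently of $s$.
\item On a simple $G_s$-module not killed by $V_s$, a general element of $V_s$
acts invertibly. There is a two-dimensional subspace of $V_s$ whose nonzero
elements are regular modulo every prime of $G_s$ of GK-dimension $2$.
\item For each $m$ there is a dense open set of points $s$ such that, for every
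extension field $L$, the nonzero elements of $V_s^m\otimes L$ are regular in
$R_s\otimes L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mf n$ be the prime radical of $G$. We use the theorem of Artin and Stafford
\cite{AS}: a semiprime noetherian cfg algebra of GK-dimension $2$, generated in
degree $1$, has a Veronese ring which agrees in positive degrees with
$B=\bigoplus\HB^0(Y_0,\mc B^{\otimes n})$. Here $\mc E$ is an order in a
semisimple algebra whose center is the structure sheaf of a reduced projective
scheme $Y_0$ of dimension $1$, and $\mc B$ is an ample invertible
$\mc E$-bimodule, twisted by an automorphism of $Y_0$. (In general \cite{AS} gives
a ring $k+I$, with $I$ a one-sided ideal cosupported on infinite orbits.
Generation in degree $1$ forces this cosupport to be empty.)

Replacing $V$ by a power, we arrange that $G/\mf n=k\oplus B_{\geq1}$. We also
arrange that $\mc B$ fixes the components of $Y_0$ and the finitely many simple
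$\mc E$-modules at the non-Azumaya points, so that $\mc B$ is locally principal.
Finally, we arrange that $V$ generates $\mc B$ and that, for two chosen points on
each curve in $Y_0$, it surjects onto the sum of the fibers of $\mc B$ at all of
these points.

Choose $\Theta$ over which these data, and a finite presentation of $\wt R$, are
defined. The form $B_\Theta$ is strongly noetherian, since $\mc B$ stays ample over
any noetherian base; see \cite[Theorem 4.5]{AZ} and \cite[Proposition 4.13]{ASZ}.
Enlarging $\Theta$, we may assume that $\mf n_\Theta$ is nilpotent, finitely
generated on each side, and has quotient $\Theta\oplus(B_\Theta)_{\geq1}$. Then
$G_\Theta$, and hence $\wt R_\Theta$, is strongly noetherian.

By \cite[Theorem 0.1]{ASZ}, a finitely generated module over a strongly noetherian
algebra over a domain of finite type over $\mb Z$ is generically flat. So we may
assume that $\wt R_\Theta$, $G_\Theta$ and the layers $\mf n^i/\mf n^{i+1}$ are
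flat. Comparing Hilbert functions shows that $t$ is regular in each $\wt R_s$.

Filter a module by $t$-torsion and by powers of $\mf n$. Then (1) follows from
Riemann-Roch on the fiber of $Y_0$. Part (2) holds because the torsion subsheaves
of the layers $\mf n^i/\mf n^{i+1}$ have bounded length. A simple module as in (3)
comes from a closed point of the fiber of $Y_0$. That point has a finite orbit,
and a general section generates $\mc B$ along it. For the subspace in (3), take
two sections, each of which generates $\mc B$ at one of the chosen points on every
curve and vanishes at the other.

For (4), apply generic flatness to $\wt R/a\wt R$ and $\wt R/\wt Ra$, where $a$ is
the universal element over an irreducible subvariety of $\mb P(V_\Theta^m)$
dominating $\Spec\Theta$. At the generic point $a$ is regular, since $R$ remains a
domain after extending $k$. So on an open set these modules have Hilbert function
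$f(n)-f(n-m)$, and $a$ is regular there. Now use noetherian induction.
\end{proof}

Fix an ultrafilter on the closed points of $\Spec\Theta$ which contains all dense
open sets. From now on assertions are made for almost all $s$, and we often omit
the subscript $s$. We write $\F=\overline{\F}_p$ for the ground field at $s$, and
$k^*\supseteq\Theta$ for the ultraproduct of these fields. The word
\emph{bounded}, and the symbols $O(\ )$ and $o(1)$, refer to uniformity in $s$; a
bound which may depend on $s$ is written $O_s(1)$. In particular $p\to\infty$, and
by (4) nonzero elements of bounded degree are regular. Projective varieties of
bounded degree and embedding dimension have a limit over $k^*$. Any finite
construction on the limit, such as a resolution of singularities, specializes to
almost all $s$.

The next lemma is the main step toward a polynomial identity. Let $L\supseteq\F$ be
algebraically closed, and let $W$ be an $R_s\otimes L$-module with subspaces
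$W_0\subset W_1\subset\cdots$. Assume that $W_nV\subseteq W_{n+1}$ and that
$\dim W_n/W_{n-1}$ is a positive constant. Fix $i$. For an interval $I=(n',n]$, an
element $a\in V^i\otimes L$ induces a square matrix
\[
a_I:W_n/W_{n'}\to W_{n+i}/W_{n'+i}.
\]
By triangularity, the corank of $a_I$ can only grow when $I$ is enlarged. We call
$W$ \emph{recurrent} if, for each $I$, the linear family $a\mapsto a_I$ is
isomorphic to the family $a\mapsto a_{I+e}$ for infinitely many $e$.

\begin{lemma}\label{pure-lem}
If $W$ is recurrent, then some $a_I$ with $a\neq0$ has corank at least $f(i)-1$.
\end{lemma}

\begin{proof}
For each $b\leq f(i)-1$ we find an interval $I$ and an irreducible closed set
$T\subseteq\mb P(V^i\otimes L)$, of codimension at most $b$, on which $a_I$ has
corank at least $b$. This is trivial for $b=0$.

Suppose that $I$ and $T$ are given and $\dim T\geq1$. Let $I'$ be the smallest
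interval containing $I$ and a disjoint recurrence $I+e$ of it. It suffices to show
that the locus in $T$ where $a_{I'}$ has corank $>b$ has a component of codimension
at most $1$. If not, some complete curve in $T$ avoids this locus. On its
normalization both $a_I$ and $a_{I'}$ have constant corank $b$. So the kernel
bundle of $a_{I'}$ is that of $a_I$, and its cokernel bundle is that of
$a_{I+e}\cong a_I$. But for a map $\mc O(-1)^l\to\mc O^l$ of constant rank, the
degree of the cokernel minus the degree of the kernel is $l\deg\mc O(1)$. Since $l$
is larger for $I'$ than for $I$, this is a contradiction.
\end{proof}

\begin{theorem}\label{PI-thm}
Let $P$ be a prime ideal of $R_s$ with $\GK R_s/P=2$. Then $R'=R_s/P$ is PI.
\end{theorem}

\begin{proof}
\emph{Step 1: localization at infinity.} Let $\wt R'$ be the Rees ring of $R'$,
and put $G'=\wt R'/t\wt R'$. Let $\mc C$ be the set of homogeneous elements of
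$\wt R'$ which are regular modulo all primes of $G'$ of GK-dimension $2$. If
$x\in\mc C$, then $G'/xG'$ has bounded Hilbert function. Hence so does $U/Ut$, for
every graded submodule $U$ of $\wt R'/x\wt R'$. So the annihilator of any
homogeneous element of $\wt R'/x\wt R'$ meets $\mc C$. It follows that $\mc C$ is an
Ore set of regular elements.

Let $\mc A\subseteq Q(R')$ be the degree zero part of $\wt R'\mc C^{-1}$, and let
$v,v'$ span the subspace in Proposition~\ref{model-prop}(3). Then $\tau=v^{-1}$ is a
normal nonunit of $\mc A$, and $V\subseteq\mc Av$. Also $\mc A$ contains the field
$K=\F(u)$, where $u=v'v^{-1}$.

Put $M=KR'$ and $M_n=KV^n$. The $K\otimes R_s$-module $M$ is generated by an element
killed by $u\otimes v-1\otimes v'$. Thus
\[
\dim_KM_n\leq f(n)-f(n-1)=cn+O(1).
\]
Let $\overline M_n$ be the image of $M_n$ in $\mc Av^n/\mc Av^{n-1}$. Right
multiplication by $v$ shows that $\dim_K\overline M_n$ is nondecreasing. It is at
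most $c$, so it is constant for $n\geq n_0$. An element $x\in\mc C$ of degree $j$
then maps $\overline M_n$ onto $\overline M_{n+j}$. Every element of
$\mc Av^n/\mc Av^{n-1}$ has the form $yx^{-1}$ with $y\in\overline M_{n+j}$.
Therefore
\begin{equation}\label{cofinal-eq}
\mc Av^n=M_n+\mc Av^{n_0}\quad\text{for }n\geq n_0,
\qquad\dim_K\mc A/\tau\mc A\leq c .
\end{equation}

\emph{Step 2: a recurrent module.} Let $\widehat{\mc A}$ be the $\tau$-adic
completion. By \eqref{cofinal-eq}, $\widehat{\mc A}[\tau^{-1}]$ is artinian. Let
$\mc Q$ be a simple factor ring of it, and let $\mc A'$ be the image of
$\widehat{\mc A}$. Consider the subrings $\mc O\supseteq\mc A'$ of $\mc Q$ which are
normalized by $\tau$ and contained in some $\mc A'\tau^{-n}$.

If $\mc O_\infty$ is the union of a chain of these, then
$\bigcap_n\mc O_\infty\tau^n$ is a proper ideal of $\mc Q$, so it is zero. By
Chevalley's lemma for the complete ring $\mc A'$, some
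$\mc O_\infty\tau^n\cap\mc A'$ lies in $\mc A'\tau$. So
$\mc O_\infty\subseteq\mc A'\tau^{-n}$. Thus there is a maximal such $\mc O$. The
usual argument for maximal orders \cite[\S5.2]{MR}, applied to $\tau$-stable ideals,
shows that the intersection of a $\tau$-orbit of maximal ideals of $\mc O$ is
invertible. There is only one orbit, because $\mc O$ is complete and $\mc Q$ is
simple. So the radical $J$ of $\mc O$ is invertible, and $\tau\mc O=J^h$ for some
$h$.

The semisimple ring $\mc O/J$ is finite-dimensional over $K$. Its center is thus a
product of function fields of curves over $\overline{\F}_p$, and every automorphism
of this center has finite order. It follows that
$\bigoplus_{n\in\mb Z}J^n/J^{n+1}$ is a product of graded-simple PI rings. So it has
a central unit of degree $-eh$ for some $e>0$. Lift this unit to $z\in\mc Q$.
Conjugation by $z$ has the form $1+\partial$, where $\partial$ raises the $J$-adic
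order. Conjugation by $z^{p^l}$ is then $1+\partial^{p^l}$.

Put $L=\overline K$, $W=L\otimes_K\mc Q$ and $W_n=L\otimes_K\mc O\tau^{-n}$. For any
interval $I$ and all large $l$, left multiplication by $z^{p^l}$ is $K$-linear on the
relevant subquotients, and it identifies $a_I$ with $a_{I+ep^l}$. So $W$ is
recurrent.

\emph{Step 3: an element with a large kernel.} Fix $i$, independent of $s$, with
$f(i)-1-ci>c^2i$. Apply Lemma~\ref{pure-lem} to the part of $W$ above $n_0$, and let
$a\in V^i\otimes L$ and $I$ be the result. Choose $n_1$ with
$\mc O\subseteq\mc A'\tau^{-n_1}$. Let $M'_n$ consist of the elements of
$L\otimes_KM_{n+n_1}$ which map into $W_n$. Then $M'_nV\subseteq M'_{n+1}$, and
$M'_n$ surjects onto $W_n/W_{n_0}$ by \eqref{cofinal-eq}. Also
$\dim M'_n\leq cn+O_s(1)$, so $\dim M'_{n+i}/M'_n\leq ci$ for infinitely many $n$.
For such $n$, if $n$ is large, $\dim M'_{n+i}/M'_na$ is at least the corank of $a_I$.
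Hence the kernel of $a$ on $M_L=L\otimes_KM$ has dimension greater than $c^2i$.

\emph{Step 4: conclusion.} Regular elements of $R'$ act injectively on $M_L$. So they
have finite-dimensional cokernel on every submodule of $M_L$. Thus $R'$ acts
faithfully on each nonzero submodule and on each infinite-dimensional subquotient.
If $M_L$ has a nonzero finite-dimensional submodule, we are done, so assume that it
has none.

We work modulo finite-dimensional $R_s\otimes L$-modules. An infinite-dimensional
cyclic module grows at least linearly. So $M_L$ has length at most $c$, and
$(R_s\otimes L)/a(R_s\otimes L)$ has length at most $ci$. The space of maps from the
second module to the first has dimension $>c^2i$. Therefore some composition factor
$\Sigma$ of $M_L$ has an endomorphism $\phi$ which is not a scalar, and hence is
transcendental over $L$.

We finish with a growth argument in the style of \cite{BS}. Represent $\Sigma$ by a
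cyclic critical module with its standard filtration. Let $\phi$ act on its largest
essential extension by a locally finite module. There are a finite-dimensional space
$U$ and an integer $j$ with $\phi(\Sigma_n)\subseteq\Sigma_{n+j}+U$ for all $n$. So
$\sum_{l\leq n}\phi^l(\Sigma_n)$ has dimension at most linear in $n$. It follows that
$\dim_{L(\phi)}L(\phi)\Sigma_n$ is bounded in $n$. Thus $R'$ acts faithfully on a
finite-dimensional $L(\phi)$-space.
\end{proof}

\section{The center and its ramification}\label{center-sec}

Choose $P$ and $R'$ as in Theorem~\ref{PI-thm}. Let $\mc D=Q(R')$ have degree $r$,
Brauer class $\alpha$ and index $r_0$, and put $N=r/r_0$. Let $\overline Z$ be the
integral closure of the ring generated by the characteristic coefficients of
$\wt R'$. It is a finitely generated normal graded domain containing $t$, and
$\overline Z\wt R'$ is finite over both $\overline Z$ and $\wt R'$
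\cite[13.9.11]{MR}. Put $\overline X=\Proj\overline Z$, a normal surface whose
function field is the center of $\mc D$.

The norms $\Nrd(vt)\in\overline Z_r$, for $v\in V$, have no common zero on
$\overline X$. Indeed, consider the fiber of $\overline Z\wt R'$ at a point of
$\Spec\overline Z$, other than the vertex, where $t$ vanishes. Its simple modules are
simple $G$-modules. They are not killed by $V$, because $\overline Z\wt R'$ is finite
over $\wt R'$. So Proposition~\ref{model-prop}(3) applies. Therefore the divisor $H$
of $t^r$ is Cartier, ample and base point free, and
$\Nrd(V^n)\subseteq\HB^0(\overline X,nH)$. We also write $H$ for its pullback to any
resolution.

\begin{proposition}\label{center-prop}
\begin{enumerate}
\item $P=0$, $H^2=c$, and the pairs $(\overline X,H)$ are bounded.
\item $r\to\infty$, and $N_E\leq c$ for each component $E$ of $H$ on $\overline X$.
\item $K_\alpha\cdot H\leq O(1/r)$.
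\end{enumerate}
\end{proposition}

\begin{proof}
(1) The ring $\overline Z\wt R'$ has rank $r^2$ over $\overline Z$. So $\wt R'$ has
multiplicity $H^2$, and $H^2\leq c$. Three general sections of $H$ define a finite map
$\psi:\overline X\to\mb P^2$ of degree $H^2<p$, and the preimage of a general line is
integral. Hence $\psi_*\mc O$ restricts on a general line to a sum of line bundles of
degree $\leq0$. So any subsheaf $\mc F\subseteq\psi_*\mc O$ of rank $\rho$ satisfies
$h^0(\mc F(n))\leq\rho\binom{n+2}2$.

Fix $n$ with $f(n)>(c-1)\binom{n+2}2$. If $0\neq a\in V^n$, then $R_s/aR_s$ has linear
growth, so $a$ is regular in $R'$. Lemma~\ref{norm-lem}(1) gives
$h^0(\overline X,nH)\geq f(n)$. Thus these sections generate a subsheaf of
$\psi_*\mc O(nH)$ of rank at least $c$. So $H^2=c$, and $|nH|$ is finite and
birational. This exhibits $\overline X$ as the normalization of a surface of bounded
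degree.

As $\wt R_s$ and $\wt R'$ have the same multiplicity, $\gr P$ has GK-dimension at most
$1$. Its multiplicity $\epsilon$ is bounded, by Proposition~\ref{model-prop}(2).
Suppose $P\neq0$, and take a bounded $i$ with $f(i)-1>\epsilon i$. For large $n$ the
multiplication
\[
(P\cap V^n)\times V^i\to P\cap V^{n+i}
\]
has no zero divisors, and its target has dimension $\dim(P\cap V^n)+\epsilon i$. This
contradicts Hopf's lemma, by which the target of such a bilinear map has dimension at
least the sum of the dimensions of the factors, minus $1$.

(2) If $r$ were bounded, then $R_\Theta\otimes k^*\subseteq\prod R_s$ would be PI,
where the product is the ultraproduct.

Put $\Gamma_0=\overline Z\wt R_s$, and complete it at the graded prime of $E$. A
complete flag of right ideals of $M_{N_E}(\mathsf D_E)$ induces a filtration with
$N_E$ nonzero $t$-torsionfree factors. Reducing modulo $t$, we see that
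$\Gamma_0/t\Gamma_0$ has a chain of submodules with $N_E$ factors of GK-dimension $2$.
Each has multiplicity at least $1$ by Proposition~\ref{model-prop}(1), and the total
multiplicity is $c$.

(3) The ring $\Gamma_0^{(r)}$ defines an order on $\overline X$. Embed it in a maximal
order $\overline\Lambda$. Then $V^{rn}\subseteq\HB^0(\overline\Lambda(nH))$, so
Riemann-Roch gives
\[
f(rn)\leq\tfrac12r^2cn^2-\tfrac12r^2(K_\alpha\cdot H)n+O_s(1).
\]
Hence $K_\alpha\cdot H\leq-2c'/r$.
\end{proof}

Since $N$ divides every $N_E$, we have $N\leq c$ and $r_0\to\infty$. We now replace $V$
by $V^{c!}$ and keep the same notation. This multiplies $H$ by $c!$, so that $H_1=H/N$
is a Cartier divisor.

\begin{theorem}\label{anti-thm}
There are a bounded resolution $\varphi:X\to\overline X$ and a bounded effective divisor
$Y\equiv-K_X$, with simple normal crossing support, such that:
\begin{enumerate}
\item $\Delta=(1-r_0^{-1})Y$, and $Y=\sum a_EE$, with $e_E=r_0$ for every component $E$;
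\item $H$ is supported on $Y$, and every exceptional curve not in $Y$ is a $(-2)$-curve
disjoint from $Y$;
\item either $X$ has a ruling, or $X=\mb P^2$ and $Y$ has a reduced component.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{center-prop}, $\Delta\cdot H$ is bounded, and every nonzero
$\delta_E$ is at least $1/2$. So the ramification curves on $\overline X$ are bounded.
Let $X$ be a bounded resolution on which these curves and the exceptional locus have
simple normal crossings. For exceptional $E$, Lemma~\ref{adj-lem} gives
$K_\alpha\cdot E\geq-1$. The inverse of the intersection matrix of the exceptional
curves has nonpositive entries. So the numbers $\delta_E$, and hence the $a_E$, are
bounded on $X$.

Call a ramified curve \emph{large} if $e_E\to\infty$, and \emph{small} otherwise. Put
\[
Y=\sum_{E\text{ large}}a_EE,\qquad\Delta_0=\sum_{E\text{ small}}\delta_EE .
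\]
The components of $H$ on $\overline X$ are large. Let $\alpha'$ be $\alpha$ multiplied by
the product of the $e_E$ for small $E$. This product is bounded, so it is prime to $p$.
The class $\alpha'$ is ramified exactly on the large curves, with the same numbers $a_E$
and with indices tending to infinity. By Lemma~\ref{cond-lem},
\[
K_\alpha=K_X+Y+\Delta_0-o(1),\qquad K_{\alpha'}=K_X+Y-o(1).
\]

Lemmas~\ref{cond-lem} and \ref{norm-lem}(2), applied to $\alpha'$, show that $K_X+Y$ is
pseudoeffective. Proposition~\ref{center-prop}(3) gives
$(K_X+Y+\Delta_0)\cdot H\leq0$. So $\Delta_0$ is exceptional and $(K_X+Y)\cdot H=0$. By
Zariski decomposition, $K_X+Y$ is numerically equivalent to an effective exceptional
$\mb Q$-divisor. Lemma~\ref{adj-lem}, applied to $\alpha'$, gives $(K_X+Y)\cdot E\geq0$
for each large $E$.

Thus if $K_X+Y\not\equiv0$, there is an exceptional curve $E\not\subset Y$ with
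$(K_X+Y)\cdot E<0$. It is a $(-1)$-curve disjoint from $Y$. Contracting such curves, we
reach $K_X+Y\equiv0$. Next we contract the exceptional $(-1)$-curves which are not in
$Y$. Each has $Y\cdot E=1$, so normal crossings are preserved. Now an exceptional curve
$E\not\subset Y$ has $K_X\cdot E=-Y\cdot E\leq0$. It is therefore a $(-2)$-curve disjoint
from $Y$. The support of $H$ is connected, so (2) follows.

On such a $(-2)$-curve, Lemma~\ref{adj-lem} gives $\Delta_0\cdot E\geq0$. Negative
definiteness forces $\Delta_0=0$. Now $\frac{r_0}{r_0-1}\Delta\leq Y$ by
Lemma~\ref{cond-lem}, while $\frac{r_0}{r_0-1}\Delta-Y$ is pseudoeffective by
Lemma~\ref{norm-lem}(2). So equality holds, and this gives (1).

Since $Y\neq0$, the surface $X$ is $\mb P^2$ or has a ruling. If $X=\mb P^2$ and $Y$ is a
triple line, blow up a point of $Y$ and repeat the argument. The new curve $E$ must be
large, since otherwise $(K_X+Y)\cdot E=2>0$. So it is not contracted, and (3) holds.
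\end{proof}

\section{The Euler characteristic of the order}\label{euler-sec}

We keep $X$ and $Y$ as in Theorem~\ref{anti-thm}. Since $r_0K_\alpha\equiv K_X$, equality
holds in Lemma~\ref{adj-lem} on every component of $Y$, for any maximal order $\Lambda$.
Summing over the layers $\mc G_E$, we obtain
\begin{equation}\label{RR-eq}
\chi(\mc L(Z))=\chi(\Lambda)+\tfrac12N^2\,Z\cdot(Z+Y)
\qquad\text{for $Z$ supported on $Y$.}
\end{equation}
The goal of this section is to prove that $N=1$, and that $\chi(\Lambda)$ is bounded
below for a suitable $\Lambda$.

\begin{lemma}\label{choice-lem}
There is a maximal order $\Lambda$ on $X$ such that:
\begin{enumerate}
\item $V\subseteq\HB^0(\mc L(H_1))$;
\item $R^1\varphi_*\Lambda$ vanishes outside $\varphi(Y)$;
\item for each component $E$ of $Y$, the Harder-Narasimhan slopes of $\mc V_E$ differ from
each other by $O(1)$.
\end{enumerate}
\end{lemma}

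\begin{proof}
Let $E\subset Y$ have coefficient $h\geq0$ in $H_1$, and let $U_0$ be a lattice in the
simple module $\mathsf D_E^N$. Since $\overline Z\wt R_s$ is finite over $\overline Z$, the
sum $U=\sum_n\pi_E^{nh}U_0V^n$ is again a lattice. It satisfies
$UV\subseteq\pi_E^{-h}U$, so $\End(U)$ has the property required in (1) at $E$. Over
$\overline X\setminus\varphi(Y)$, choose a maximal order containing $R_s$.

A singular point of $\overline X\setminus\varphi(Y)$ is a rational double point. The class
$\alpha$ is unramified near the exceptional fiber. It is trivial on the formal
neighborhood of that fiber, by Tsen's theorem and the vanishing of $\HB^2$. So our order is
formally $\End(M)$, for a reflexive module $M$. By \cite[Lemma 1.1]{AV},
$\wt M=\varphi^*M/\text{torsion}$ is locally free and globally generated, and
$R^1\varphi_*\wt M^\vee=0$. Hence $R^1\varphi_*\mc End(\wt M)=0$. We use $\mc End(\wt M)$
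along this fiber, and so obtain (1) and (2).

Now vary $\Lambda$ along $Y$, subject to (1). All these orders contain one fixed order, so
$\chi(\Lambda)$ is bounded above for the given $s$. Choose $\Lambda$ with $\chi(\Lambda)$
maximal. We prove (3) by an elementary modification, as in \cite{La}.

Suppose that the Harder-Narasimhan filtration of $\mc V=\mc V_E$ has a step $\mc V^+$ at
which consecutive slopes differ by more than $H_1\cdot E+|E^2|$. Put
$\mc V^-=\mc V/\mc V^+$. By Lemma~\ref{adj-lem}, every global section of $\mc G_E(H_1)$
preserves this step. Let $\Lambda^\circ\subset\Lambda$ be the preimage of the stabilizer of
$\mc V^+$. Let $\Lambda'$ be the other maximal order containing $\Lambda^\circ$. Then
$\Lambda'$ also satisfies (1). Lifting idempotents locally puts these orders in block form,
and shows that
\[
\Lambda/\Lambda^\circ\cong\mc Hom(\mc V^+,\mc V^-),\qquad
\Lambda'/\Lambda^\circ\cong\mc Hom(\mc V^-,(\mc V^+)'\otimes\mc N_E).
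\]
These bundles have the same rank. The slope of the second exceeds that of the first by
$2(\mu(\mc V^+)-\mu(\mc V^-))+E^2>0$. So $\chi(\Lambda')>\chi(\Lambda)$, a contradiction.
\end{proof}

Fix this $\Lambda$. Let $Y'$ be the reduced sum of the nonexceptional components of $Y$, and
put
\[
\Gamma(j)=\bigoplus_{n\geq0}\HB^0\big(\mc L(nH_1-jY')\big)t^n,\qquad\Gamma=\Gamma(0).
\]
The ring $\Gamma$ contains $\wt R_s$ and is finite over it on both sides. We call a finitely
generated graded module \emph{negligible} if its GK-dimension is at most $1$. The ring
$\wt R_s$ need not be a maximal order, and the next lemma controls its conductor.

\begin{lemma}\label{conductor-lem}
There is a bounded $j$ such that $\Gamma(j)/(\Gamma(j)\cap\wt R_s)$ is negligible.
\end{lemma}

\begin{proof}
By \eqref{RR-eq}, $\dim(\Gamma/\wt R_s)_n=\epsilon n+O_s(1)$, where
$\epsilon=\frac12NY\cdot H-c'$ is bounded.

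Let $E\not\subset Y$ be a nonexceptional curve, and let $\mf P_E$ be the corresponding prime
of $\Gamma$. The fiber of $\Lambda$ at the generic point of $E$ is $M_r(\F(E))$. We claim that
the subalgebra $\mc B$ spanned over $\F(E)$ by the image of $R_s$ is the whole fiber. The
quotient by $\mc B$ gives a factor module of $\Gamma/\wt R_s$, so
\[
(r^2-\dim\mc B)(E\cdot H)/r\leq\epsilon .
\]
Suppose that $\mc B$ has an invariant subspace of dimension $r'$, with $0<r'<r$. This subspace
and its quotient give graded $\wt R_s$-modules of multiplicities $r'(E\cdot H)/r$ and
$(r-r')(E\cdot H)/r$. Both are at least $1$. As $r^2-\dim\mc B\geq r'(r-r')$, we get
$\epsilon\geq r/2$. If instead $\mc B$ is proper and irreducible, then $\dim\mc B\leq r^2/2$ by
Tsen's theorem, and again $\epsilon\geq r/2$. Since $r\to\infty$, the claim follows. So
$\mf P_E\cap\wt R_s$ is a prime whose factor ring has graded Goldie rank $r$.

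Filter the bimodule $\Gamma/\wt R_s$ so that each factor has prime annihilators and is
torsionfree modulo them on both sides. If one annihilator of a factor were
$\mf P_E\cap\wt R_s$, that factor would have uniform dimension at least $r$ on the other side.
Its multiplicity would then be at least $r>\epsilon$, which is impossible. Let $\mf a$ and
$\mf b$ be the products of the right and of the left annihilators. Then
$\Gamma\mf a\mf b\Gamma\subseteq\wt R_s$, and this ideal lies in no $\mf P_E$ with
$E\not\subset Y$. So the assertion of the lemma holds for some $j$, possibly depending on $s$.

Call $i$ \emph{good} if the map $\Gamma(i)\cap\wt R_s\to\Gamma(i)/\Gamma(i+1)$ has negligible
cokernel. At most $\epsilon$ integers are not good. If $i$ and $i'$ are good, then these
cokernels are killed by ideals $\mf c,\mf c'$ with negligible factor rings. The image for $i+i'$
then contains the image of $\Gamma(i)\mf c\mf c'\Gamma(i')$, which is everything at the generic
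points of $Y'$. So $i+i'$ is good. Therefore every $i\geq2\epsilon+2$ is good. Together with the
previous paragraph, this shows that $j=2\epsilon+2$ works.
\end{proof}

\begin{theorem}\label{euler-thm}
We have $N=1$, so that $\mc D$ is a division ring, and $\chi(\Lambda)\geq-O(1)$.
\end{theorem}

\begin{proof}
Take $j$ from Lemma~\ref{conductor-lem}, and put $Z_n=nH_1-jY'$ and
$U_n=V^n\cap\HB^0(\mc L(Z_n))$. We first prove, uniformly in both $s$ and $n\geq0$, that
\begin{equation}\label{key-eq}
\dim U_n\geq\tfrac12N^2Z_n\cdot(Z_n+Y)-O(1).
\end{equation}

Let $\mc F_n=\mc L(nH_1)/\mc L(Z_n)$ and $M=\bigoplus_{n\in\mb Z}\HB^0(\mc F_n)$. Since $H$ is
ample on $Y'$, Lemmas~\ref{adj-lem} and \ref{choice-lem}(3) show that $M_n=0$ for $n\leq-O(1)$.
Let $M'\subseteq M$ be the image of $\wt R_s$, and write $\dim M'_n=\epsilon'n+O_s(1)$.

Choose $v\in V$ whose norm vanishes on no component of $Y'$. Then choose $v'\in V$ whose norm is
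nonzero at the zeros of $\Nrd(v)$ on $Y'$. Right multiplication by $v$ is injective on $\mc F_n$.
Left multiplication by $v'$ is bijective on the finite length sheaves $\mc F_n/\mc F_{n-1}v$.
Put
\[
M''=\{x\in M\mid xv^l\in M'\text{ for some }l\}.
\]
This is a finitely generated left module containing $M'$, so $M''v^l\subseteq M'$ for a single
$l$. Thus $M''$ also has multiplicity $\epsilon'$. Moreover $M''\cap Mv=M''v$, so
$M''_n/M''_{n-1}v$ embeds in $\HB^0(\mc F_n/\mc F_{n-1}v)$. Left multiplication by $v'$ now shows
that $\dim M''_n-\dim M''_{n-1}$ is nondecreasing in $n$. It is therefore always at most
$\epsilon'$. Hence $\dim M'_n\leq\epsilon'n+O(1)$, and
\[
\dim U_n\geq f(n)-\epsilon'n-O(1).
\]
On the other hand, Lemma~\ref{conductor-lem} and \eqref{RR-eq} give
\[
f(n)-\epsilon'n+O_s(1)=\dim U_n=\tfrac12N^2Z_n\cdot(Z_n+Y)+O_s(1).
\]
So the two polynomials in $n$ have the same nonconstant terms. Their constant terms are bounded,
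and \eqref{key-eq} follows.

We use \eqref{key-eq} at two scales. First fix a large $n$ and let $s$ vary. The nonzero elements
of $U_n$ are invertible, so Lemma~\ref{norm-lem}(1) gives
\[
\dim U_n\leq h^0(X,NZ_n)=\tfrac12NZ_n\cdot(NZ_n+Y)+O(1),
\]
with error independent of $n$. Thus $(N^2-N)\,Y\cdot Z_n$ is bounded above independently of $n$.
Since $Y\cdot H>0$, this forces $N=1$.

Now fix $s$, and let $n$ be a large multiple of $r$. Then
$\mc L(Z_n)=\mc L(-jY')\otimes\mc O((n/r)H)$, so
\[
\dim U_n\leq h^0(\mc L(Z_n))=\chi(\Lambda)+\tfrac12Z_n\cdot(Z_n+Y)
+\operatorname{length}R^1\varphi_*\mc L(-jY').
\]
By \eqref{key-eq} it remains to bound this length. There is no contribution outside $\varphi(Y)$,
by Lemma~\ref{choice-lem}(2). The exceptional fibers over $\varphi(Y)$ lie in $Y$. Choose a bounded
effective divisor $Z$, supported on these fibers, with $-Z$ ample on them. Filter $\mc L(-jY')$ by
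the sheaves $\mc L(-jY'-lZ)$, and refine the filtration one curve at a time. By
Lemma~\ref{adj-lem} the layers are line bundles on curves of bounded genus. Their degrees are
independent of $s$ and tend to infinity with $l$. The theorem on formal functions gives the required
bound.
\end{proof}

\section{The main classification theorem}\label{main-sec}

Let $D^*$ be the quotient division ring of $R_\Theta\otimes k^*$. It is a subring of the ultraproduct
of the division rings $\mc D$. We say that an element $b=(b_s)$, or a space of bounded dimension,
\emph{lies in $D^*$} if its image in the ultraproduct does.

\begin{lemma}\label{height-lem}
Let $U_n\subseteq\HB^0(\mc L(nH))$ be subspaces lying in $D^*$, with
$\dim U_n\geq\frac12H^2n^2-O(n)$. Suppose that there is a bounded divisor $Z$ with
$\Nrd(U_n+bU_n)\subseteq\HB^0(X,nH+Z)$ for all $n$. Then $b$ lies in $D^*$.
\end{lemma}

\begin{proof}
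By Lemma~\ref{norm-lem}(1), $\dim(U_n+bU_n)\leq\frac12H^2n^2+O(n)$. So $bU_n\cap U_n\neq0$ for some
bounded $n$, unless $b=0$.
\end{proof}

Taking $U_n=V^n$, we see that $\HB^0(\mc L(Z))$ lies in $D^*$ for every bounded effective $Z$
supported on $Y$. Also $h^2(\mc L(Z))=0$ for such $Z$. Indeed, a nonzero section of the Serre dual
would have as its norm an effective divisor numerically equivalent to $-Z-Y$. So by \eqref{RR-eq}
and Theorem~\ref{euler-thm},
\begin{equation}\label{gen-eq}
h^0(\mc L(nH))\geq\tfrac12H^2n^2-O(1),\quad
\text{and the spaces }\HB^0(\mc L(nH))\text{ lie in }D^*\text{ and generate it.}
\end{equation}

We may assume that $X$ has a ruling. Otherwise $X=\mb P^2$, and we blow up a general point $x$ of a
reduced component $E$ of $Y$. The cover $\wt E\to E$ is \'etale over $x$. Lifting its $r$ idempotents
shows that the completion of $\Lambda$ at $x$ is the ring of $r\times r$ matrices which are triangular
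modulo $E$. On the blowup, let $\Lambda'$ be given by the matrices which are triangular modulo the
strict transform of $E$. This is a maximal order whose derived direct image is $\Lambda$, so
$\chi(\Lambda')=\chi(\Lambda)$. Its ramification divisor is $(1-r^{-1})Y^\sharp$, where the strict
transform $Y^\sharp$ of $Y$ is anticanonical and ample of degree $8$.

The spaces $U_n=\HB^0(\mc L'(nY^\sharp))\subseteq\HB^0(\mc L(nY))$ lie in $D^*$ and have dimension at
least $4n^2-O(1)$. If $v\in V\subseteq\HB^0(\mc L(lY))$, then $U_nv$ and $U_{n+l}$ both lie in
$\HB^0(\mc L((n+l)Y))$. This space has dimension at most $9n^2/2+O(n)$, so the two subspaces meet for
a bounded $n$. Thus the $U_n$ generate $D^*$. So \eqref{gen-eq} holds on the blowup with $Y^\sharp$ in
place of $H$, and we rename accordingly.

\begin{proposition}\label{lift-prop}
There are function fields $K\subseteq L$ of curves over $k^*$, an automorphism $\sigma$ of $L$, and a
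filtered subring $U\subseteq D^*$ generating $D^*$, such that
\[
\gr U=K\oplus L\tau\oplus L\tau^2\oplus\cdots\subseteq L[\tau;\sigma].
\]
Either $K=L$, or $[L:K]=2$ and $\sigma$ has infinite order.
\end{proposition}

\begin{proof}
Let $\pi:X\to C$ be a bounded ruling, with fiber $F$ and generic fiber $X_\eta$. Since $Y\cdot F=2$,
we can choose a component $E$ of $Y$ with $d=E\cdot F\in\{1,2\}$. For $n\geq0$ put
\[
U^s_n=\HB^0(X_\eta,\mc L(nE)).
\]
Taking norms in the Serre dual shows that $\HB^1(X_\eta,\mc L(nE))=0$. So
$\dim_{\F(C)}U^s_n=r(1+nd)$. The ring $K_s=U^s_0$ is a domain of dimension $r$ over $\F(C)$. By Tsen's
theorem it is the function field of a smooth curve $\wt C$. It embeds in $\kappa_E$ with index $d$, and
$U^s_n/U^s_{n-1}$ is the generic fiber of $\mc G_E(nE)$.

The curves $\wt E$ and $\wt C$ have bounded genus. So the functions of bounded degree on them form, in
the ultraproduct, function fields $L$ and $K$ of curves over $k^*$, with $[L:K]=d$. Let $\tau$ be a
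rational section of $\mc G_E(E)$ with bounded divisor, and let $\sigma$ be the automorphism of $L$ which
it induces. If $d=2$, then $a_E=1$. In that case $\sigma_E$ has order $r$, so $\sigma$ has infinite
order.

A nonzero section of $\mc L(nH)$, with $n$ bounded, vanishes to bounded order along $E$, as its norm
shows. Its leading term along $E$ is then a section of a line bundle $\mc G_E(Z)$, with $Z$ bounded and
supported on $Y$. Every element of $D^*$ is a fraction of such sections. Hence
\begin{equation}\label{lead-eq}
\text{the leading term along $E$ of any element of $D^*$ lies in }L[\tau^{\pm1};\sigma].
\end{equation}

Over a dense open subset of $C$, the sheaf $\mc L(Z)$ is a left $\mc O_{\wt C}$-module. Let $\mf d$ be a
general effective divisor of bounded degree on $\wt C$, and let $\mc L(Z,\mf d)$ be obtained by allowing
poles along $\mf d$ on the left. The norms of its sections have poles only along $Z$ and $\deg\mf d$
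fibers. By Lemma~\ref{height-lem} and \eqref{gen-eq}, $\HB^0(\mc L(nE,\mf d))$ lies in $D^*$ for each
fixed $n$.

The sheaf $R^1\pi_*\mc L(nE)$ is torsion. So $\chi(\pi_*\mc L(nE))\geq\chi(\mc L(nE))\geq-O(1)$, by
Theorem~\ref{euler-thm}. Therefore
\[
h^0(\mc L(nE,\mf d))\geq(1+nd)\deg\mf d-O(1).
\]
For $n=0$ this is a subspace of $\HB^0(\wt C,\mf d)$ of bounded codimension. Any function of bounded
degree is a ratio of two elements of it, once $\deg\mf d$ is large enough. Thus $K\subseteq D^*$. For
general $n$, the sections lying in a proper $K_s$-subspace of $U^s_n$ form a space of dimension at most
$nd\deg\mf d+O(1)$. So when $\deg\mf d$ is large, $\HB^0(\mc L(nE,\mf d))$ spans $U^s_n$ over $K_s$.

Let $U_n$ be the intersection of $D^*$ with the ultraproduct of the $U^s_n$, and put $U=\bigcup U_n$. By
\eqref{lead-eq} and the last paragraph, $U_0=K$ and $U_n/U_{n-1}=L\tau^n$.

If $E$ is the only horizontal component of $Y$, then $U$ contains all the spaces $\HB^0(\mc L(nH))$.
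Otherwise $d=1$ and there is a second section $E'$ in $Y$. Take $w\in U_1\setminus K$. Its residue along
$E'$ lies in $K$, by \eqref{lead-eq} for $E'$. Subtracting it, we may assume that $w$ vanishes along
$E'$. Then $\HB^0(\mc L(nH))w^l\subseteq U$ for large $l$. In either case $U$ generates $D^*$.
\end{proof}

It remains to identify the quotient ring of $U$. In the next two lemmas the ground field is any
algebraically closed field of characteristic zero.

\begin{lemma}\label{conic-lem}
Let $U$ be a filtered algebra with $\gr U$ as in Proposition~\ref{lift-prop}. Assume that $[L:K]=2$, with
involution $\iota$, and that $\sigma$ has infinite order. Then either $Q(U)\cong L(\tau;\sigma)$, or else
$\iota\sigma\iota=\sigma^{-1}$ and $Q(U)\cong L(\tau;\sigma)^\iota$, where $\iota(\tau)=\tau^{-1}$.
\end{lemma}

\begin{proof}
For an automorphism $\rho$ of $L$, let $L_\rho$ be the $K$-bimodule $L$ with right action through $\rho$.
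It is killed by a maximal ideal of $K\otimes K$, and this ideal determines and is determined by the double
coset $\langle\iota\rangle\rho\langle\iota\rangle$. The double cosets of the $\sigma^n$ with $n\geq0$ are
distinct. So the filtration of $U$ splits as a bimodule, say $U=K\oplus L_\sigma\oplus L_{\sigma^2}\oplus\cdots$.

Put $\iota'=\sigma\iota$. The map $x\otimes y\mapsto(x\sigma(y),x\iota'(y))$ identifies
$L_\sigma\otimes_KL_\sigma$ with $L_{\sigma^2}\oplus\mc R$, where $\mc R=L_{\sigma\iota\sigma}$. Decomposing
the higher tensor powers in the same way shows that $\gr U=T_K(L_\sigma)/(\mc R)$. Multiplication in $U$ gives
a bimodule map $\phi:\mc R\to K\oplus L_\sigma$, and
\[
U=T_K(L_\sigma)/(q-\phi(q)\mid q\in\mc R).
\]
If $\phi=0$, then $U\cong\gr U$ and $Q(U)\cong L(\tau;\sigma)$.

Otherwise $\sigma\iota\sigma$ lies in the double coset of $1$ or of $\sigma$. Of the six possibilities, all but
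$\sigma\iota\sigma=\iota$ force $\sigma$ to have finite order. So $\iota'$ is an involution, and
$\phi(q)=\Tr_{L/K}(\gamma q)$ for some $\gamma\in L^\times$. The intersection
$(\mc R\otimes L_\sigma)\cap(L_\sigma\otimes\mc R)$ is the summand of $L_\sigma^{\otimes3}$ with coordinate
$x\otimes y\otimes z\mapsto x\iota'(y)z$. On this summand $\phi\otimes1$ is multiplication by $\gamma$, and
$1\otimes\phi$ is multiplication by $\iota'(\gamma)$. Associativity gives $\gamma=\iota'(\gamma)$.

Rescaling $L_\sigma$ by $b\in L^\times$ multiplies $\gamma$ by $b\,\iota'(b)$. By Tsen's theorem we can thus make
$\gamma=1$. So there is only one algebra with $\phi\neq0$, and $L[\tau^{\pm1};\sigma]^\iota$ is such an algebra.
\end{proof}

The following description of the Sklyanin skew field goes back, we believe, to Van den Bergh. We derive it from
the calculations with point spaces in \cite{Ro}.

\begin{lemma}\label{skl-lem}
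Let $L$ be the function field of an elliptic curve, $\sigma$ a translation of infinite order, and $\iota$ an
involution with $\iota\sigma\iota=\sigma^{-1}$. Then $L(\tau;\sigma)^\iota\cong D(S)$ for a generic Sklyanin
algebra $S$.
\end{lemma}

\begin{proof}
Take $S$ with automorphism $\rho$, where $\rho^3=\sigma$, and with central element $g\in S_3$. For a point $q$,
let $W(q)=\langle w,x\rangle\subset S_1$ be its point space, and let $K_q$ be the field generated by $wx^{-1}$. By
\cite[Lemmas 4.1 and 4.2]{Ro},
\[
S_1W(\rho q)=W(q)S_1,\qquad K_qW(q)=K_qx=xK_{\rho^{-2}q}.
\]
Also $\dim_{K_q}K_qS_n\leq n+1$, because $K_qS$ is a factor of a line module over $K_q\otimes S$.

Fix a point $y$, and put $K=K_y$ and $U_n=K(W(y)S_2)^ng^{-n}$. Note that $1\in U_1$. Moving the point spaces to the
left shows that $\dim_KU_n\leq2n+1$. The $g$-adic leading terms of elements of $U_n$ already span
$K\oplus L\tau\oplus\dots\oplus L\tau^n$, where $[L:K]=2$. So they account for all of $U_n$.

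Let $q=\rho^{-2}y$. Then $K_qS_2$ has dimension $3$, and $K_qS_2W(y)=K_qW(q)S_2$ has dimension at most $3$. It
follows that $K_qS_2$, and hence $U_1$, is stable under right multiplication by $K$. Thus $U=\bigcup U_n$ is a ring
as in Lemma~\ref{conic-lem}. Its quotient ring is $D(S)$ by \cite[Theorem 1.1(1)]{Ro}. Artin shows in \cite{Ar},
using valuations, that $D(S)\not\cong L(\tau;\sigma)$. So $D(S)$ is the fixed ring. The choice of $\iota$ is
immaterial, since any two choices are conjugate under a translation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
If $R$ is PI, then $Q(R)$ is finite over its center. Otherwise, take $U\subseteq D^*$ as in
Proposition~\ref{lift-prop}. If $K=L$, then $U$ is an Ore extension $K[w;\sigma,\delta]$. Either $\sigma=1$ or
$\delta$ is inner, so $D^*$ is on the list.

If $[L:K]=2$, then by Lemma~\ref{conic-lem} we need only consider $D^*=L(\tau;\sigma)^\iota$. A curve with an
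automorphism of infinite order is elliptic or rational. The elliptic case is Lemma~\ref{skl-lem}. In the rational
case we can choose a coordinate $z$ so that one of the following holds.
\begin{itemize}
\item $\sigma(z)=qz$ and $\iota(z)=z^{-1}$. Then $D^*$ is the fixed ring of $k^*_q(x,y)$ under
$(x,y)\mapsto(x^{-1},y^{-1})$. This is isomorphic to $k^*_q(x,y)$, by \cite[\S13.6]{SV}; see also \cite{Fr}.
\item $\sigma(z)=z+1$ and $\iota(z)=-z$. Put $\tau=x$ and $z=-x\,d/dx$, so that $\iota$ is induced by
$x\mapsto x^{-1}$. The fixed ring is the skew field of differential operators over $k^*(x+x^{-1})$.
\end{itemize}
Thus $D^*=Q(R_\Theta\otimes k^*)$ is on Artin's list over $k^*$.

The division rings involved are finitely generated. So the isomorphism is defined over a countable algebraically
closed field $k_1$ with $\Theta\subseteq k_1\subseteq k^*$. Since $k$ is uncountable, $k_1$ embeds in $k$ over
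$\Theta$. Extending scalars from $k_1$ to $k$ shows that $Q(R)$ is on Artin's list.
\end{proof}

\end{document}
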